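# Analyticity of entropy and Hausdorff dimension in the presence of cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical exponent of a relatively Anosov representation of any relatively hyperbolic group is jointly real analytic in the length functional and in cusp-preserving deformations. Consequently, the Hausdorff dimension of the limit set of every finitely generated Kleinian group varies analytically under quasiconformal deformation. We construct pressure metrics on the Zariski dense locus for simple target groups. We also give a type-preserving analytic family of geometrically finite groups in ℍ⁴ whose Hausdorff dimension is not C³.

## 1. Introduction

### Previous results

Ruelle [R] proved that the Hausdorff dimension of the limit set is real analytic on the quasifuchsian space of a closed surface. A Kleinian group has *Ruelle's property* if this dimension is analytic along every analytic family of quasiconformal deformations. Without cusps the question is settled. After work of Anderson–Rocha [AR], Bridgeman–Canary–Labourie–Sambarino [BCLS] proved analyticity for convex cocompact and Anosov representations, and constructed pressure metrics (see also [Sa]).

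With cusps, the known analyticity results rely on special Markov codings.

- Bray–Canary–Kao [BCK] treat quasiconformal deformations of finitely generated Fuchsian groups. Bray–Canary–Kao–Martone [BCKM] treat cusped Hitchin and related representations of Fuchsian groups.
- Huo–Shao [HS] obtain Ruelle's property for torsion-free geometrically finite groups in ℍ³ that have an even-cornered fundamental polyhedron.

For general relatively Anosov groups, the best regularity result I know is due to Reyes–Wang [RW] and Kim–Oh–Zimmer [KOZ]. They show that for a *fixed* representation the critical exponent is C¹ in the length functional. Reyes and Wang note that thermodynamic formalism is not yet available in this setting. Schapira–Tapie [ST] prove C¹ dependence of entropy on the metric for negatively curved manifolds with an entropy gap at infinity.

### New results

Let G be a connected semisimple Lie group with finite center and no compact factors. Let κ: G→𝔞⁺ be its Cartan projection and θ a nonempty symmetric set of simple roots. Let 𝔞_θ\* be the span of the corresponding fundamental weights.

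Let (Γ,𝒫) be a finitely generated non-elementary relatively hyperbolic group with Bowditch boundary M. A representation ρ: Γ→G is *relatively θ-Anosov* if:

- α(κ(ρ(γ)))→∞ as γ→∞, for every α∈θ;
- its limit set in G/P_θ consists of pairwise transverse flags and is equivariantly homeomorphic to M.

In rank one this means geometrically finite with peripheral structure 𝒫. For φ∈𝔞_θ\*, let δ(ρ,φ) be the critical exponent of ∑_γ e^{−sφ(κ(ρ(γ)))}.

Let (ρ_u) be a family of relatively θ-Anosov representations, real analytic in a parameter u in a connected manifold U. Call it **cusp-preserving** if for every P∈𝒫:

- **(C1)** for each p∈P, the eigenvalues of Ad ρ_u(p) do not depend on u;
- **(C2)** for all u,v∈U, sup_{p∈P} ‖κ(ρ_u(p))−κ(ρ_v(p))‖<∞.

Both conditions hold if the restrictions ρ_u|_P are conjugate, which is the usual hypothesis. They also allow cusp shapes to change.

**Theorem A.** *For a cusp-preserving family, the set where δ(ρ_u,φ)<∞ is open in U×𝔞_θ\*, and (u,φ)↦δ(ρ_u,φ) is real analytic on it.*

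**Corollary B.** *Every finitely generated discrete subgroup of PSL(2,ℂ) has Ruelle's property. So does every geometrically finite subgroup of Isom⁺(ℍⁿ), n≥3.*

Now fix φ with δ(u):=δ(ρ_u,φ) finite on U. Put ℓ_u(γ)=lim φ(κ(ρ_u(γⁿ)))/n. Let R_T(u) be the set of loxodromic conjugacy classes with ℓ_u≤T. Following [BCLS], define

$$I(u,v)=\lim_{T\to\infty}\frac1{\#R_T(u)}\sum_{[\gamma]\in R_T(u)}\frac{\ell_v(\gamma)}{\ell_u(\gamma)},\qquad J(u,v)=\frac{\delta(v)}{\delta(u)}I(u,v).$$

**Theorem C.** *The limit exists and J is analytic on U×U. The function J(u,·) is critical at u, and its Hessian 𝐏_u there is nonnegative. If G is simple and ρ_u is Zariski dense, then 𝐏_u(X)=0 exactly when the class of X in H¹(Γ,𝔤_{Ad ρ_u}) vanishes.*

So for simple G, 𝐏 is an analytic Riemannian metric on any cusp-preserving family immersed in the Zariski dense part of the character variety. We also show that the growth indicator of a Zariski dense relatively Anosov group is analytic in the interior of the limit cone (Corollary 8.3). It was known to be C¹ [RW].

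Condition (C1) cannot be dropped.

**Theorem D.** *There is an analytic family ρ_ϑ: F₂→Isom⁺(ℍ⁴) of faithful geometrically finite representations, with the same parabolic elements and satisfying (C2), such that the Hausdorff dimension of the limit set is not C³ on any neighborhood of ϑ=0.*

### Method

Canary–Zhang–Zimmer [CZZ] used resolution of singularities to show that peripheral Poincaré series diverge at their critical exponents. This gives an entropy gap of Dal'bo–Otal–Peigné type. The same resolution gives a linear lower bound for φ∘κ. We combine the two into an exponential moment bound, (6.1), which makes a transfer operator holomorphic in the cocycle.

No Markov coding is needed. We choose contracting branches as in Sullivan's expansion argument [Su] and Weisman's relative automata [W], and glue them with a partition of unity. Complexifying the limit map is an idea from [BCLS]. Here we define the metric on M from the complexified family itself, which removes the need for Hölder estimates at the cusps.

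## 2. Background

The group Γ acts minimally on the perfect compact space M as a convergence group. We write γ_n→x, γ_n⁻¹→y when γ_n converges to x locally uniformly on M∖{y}. Every point y∈M is of one of two types.

- *Conical:* there are γ_n and a≠b with γ_n⁻¹y→a and γ_n⁻¹→b.
- *Bounded parabolic:* its stabilizer Q is a conjugate of a member of 𝒫, is finitely generated, and acts properly and cocompactly on M∖{y}. We call such Q *peripheral*.

There are only countably many parabolic points. Let |γ| be the distance from the identity to γ in a Groves–Manning cusp space.

A *cocycle* is a map τ: Γ×M→ℂ with τ(γγ′,x)=τ(γ,γ′x)+τ(γ′,x). For a continuous real cocycle τ, a probability measure μ is *τ-conformal* if

$$\int e^{-\tau(\gamma,x)}f(\gamma x)\,d\mu(x)=\int f\,d\mu\qquad(\gamma\in\Gamma,\ f\in C(M)).$$

Such a measure has full support. The existence of an atomless conformal measure is unaffected by adding a continuous coboundary to τ.

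We use the following known facts about a relatively θ-Anosov representation ρ.

**(F1)** ([CZZ, Props. 4.3, 4.6], [Q, §6].) There are representations Φ_j: G→SL(d_j,ℝ) whose highest weights χ_j form a basis of 𝔞_θ\*, with log‖Φ_j(g)‖=χ_j(κ(g)) for suitable Euclidean norms. Each ρ^j=Φ_j∘ρ has continuous equivariant maps ξ^j and H^j from M to lines and hyperplanes, with ξ^j(x)⊂H^j(y) if and only if x=y. If γ_n→x and γ_n⁻¹→y, every limit point of ρ^j(γ_n)/‖ρ^j(γ_n)‖ has image ξ^j(x) and kernel H^j(y).

Let v^j(x) be a unit vector in ξ^j(x). The Iwasawa cocycle of φ=∑c_jχ_j is ∑c_j log‖ρ^j(γ)v^j(x)‖.

**(F2)** ([CZZ, Thms. 4.4, 10.1].) We have log‖ρ^j(γ)‖≤C|γ|. Moreover, δ(ρ,φ)<∞ if and only if φ(κ(ρ(γ)))≥c|γ|−C for some c,C>0.

**(F3)** ([CZZ, Cor. 7.2, Lem. 8.2].) Suppose δ=δ(ρ,φ)<∞. Then δ>0, and δ(ρ|_Q,φ)<δ for every peripheral Q. There is an atomless conformal measure for δ times the Iwasawa cocycle of φ.

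**(F4)** (A weak form of the counting theorem of [BCZZ], used only for Theorem C.) If δ=δ(ρ,φ)<∞, the number of loxodromic conjugacy classes of φ-length at most T is e^{(δ+o(1))T}.

By (F1), if γ_n⁻¹→y and K⊂M∖{y} is compact, then

$$\inf_{n,\ x\in K}\frac{\|\rho^j(\gamma_n)v^j(x)\|}{\|\rho^j(\gamma_n)\|}>0,\qquad \frac{\|\wedge^2\rho^j(\gamma_n)\|}{\|\rho^j(\gamma_n)\|^2}\to0. \tag{2.1}$$

Passing to subsequences, we deduce

$$\max_{x\in M}\log\|\rho^j(\gamma)v^j(x)\|=\log\|\rho^j(\gamma)\|+O(1). \tag{2.2}$$

On ℙ(ℂ^d) we use the metric d([v],[w])=‖v∧w‖, for unit vectors v,w. It equals the norm of the difference of the orthogonal projections onto the two lines, and

$$d([gv],[gw])\le \frac{\|\wedge^2g\|}{\|gv\|\,\|gw\|}\,d([v],[w]). \tag{2.3}$$

Write ‖f‖_{Lip(K)} for the supremum norm plus the Lipschitz constant on K. If w is supported in K, then wF extended by zero satisfies

$$\|wF\|_{\mathrm{Lip}(M)}\le\|w\|_{\mathrm{Lip}(M)}\|F\|_{\mathrm{Lip}(K)}. \tag{2.4}$$

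**Setting for §§3–6.** Theorem A is local. We take U to be a ball about 0 in ℝⁿ and work near (0,φ₀), rescaling so that δ(ρ₀,φ₀)=1. Put N(γ)=φ₀(κ(ρ₀(γ))), and let σ be the Iwasawa cocycle of (ρ₀,φ₀). From now on v^j(x) refers to ρ₀.

Extend the images of the generators holomorphically. This gives representations ρ_z^j: Γ→SL(d_j,ℂ) for z in a neighborhood of a closed ball 𝔹⊂ℂⁿ about 0, since relations persist by the identity theorem. We shrink 𝔹 finitely many times.

## 3. Complexified cusps

**Lemma 3.1.** *For each peripheral Q there is C such that*

$$\|\rho^j_z(p)-\rho^j_0(p)\|\le C|z|\,\|\rho^j_0(p)\|\qquad(p\in Q,\ z\in\mathbb B).$$

*Also, log‖ρ_z^j(γ)‖≤C|γ| for all γ∈Γ and z∈𝔹.*

*Proof.* Drop j. A fixed multiple of each weight of the complexified Lie algebra lies in the root lattice. So a fixed power of each eigenvalue of Φ(g) is a product of integer powers of eigenvalues of Ad g. By (C1), the eigenvalues of ρ_u(p) therefore lie in a countable set, and by continuity they are constant. Hence t(a)=tr ρ_u(a) is independent of u for every a in the group algebra 𝒜=ℝ[Q].

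The two-sided ideal ℐ={a : t(ab)=0 for all b∈𝒜} contains ker ρ₀, so it has finite codimension. All positive powers of an element of ρ_u(ℐ) have trace zero. Thus ρ_u(ℐ) is an algebra of nilpotent d×d matrices, and ρ_u(ℐ^d)=0 for all u. By the identity theorem, ρ_z(ℐ^d)=0.

The ideal ℐ is finitely generated as a left ideal. Indeed, write 𝒜=V⊕ℐ with 1∈V, and let π be the projection to V. Let ℐ′⊂ℐ be the left ideal generated by the elements sv−π(sv), where s runs over a finite symmetric generating set of Q and v over a basis of V. Then V+ℐ′ is a left ideal containing 1, so ℐ′=ℐ. It follows that each ℐ^m/ℐ^{m+1} is a finitely generated 𝒜/ℐ-module. So 𝒜/ℐ^d is finite dimensional.

The functions z↦ρ_z(a), a∈𝒜, thus form a finite dimensional space. Evaluations at real points separate its elements, so evaluations at finitely many real points u_i define a norm on it. Equivalence of norms and (C2) give

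$$\sup_{z\in\mathbb B}\|\rho_z(p)\|\le C\max_i\|\rho_{u_i}(p)\|\le C'\|\rho_0(p)\|.$$

The Schwarz lemma gives the first claim.

For the second, cut a cusp-space geodesic from the identity to γ at its visits to Γ. This writes γ=g₁⋯g_m with ∑|g_i|=|γ|, where each g_i≠1 is a generator or lies in some P∈𝒫. The first claim and (F2) give log‖ρ_z(g_i)‖≤C|g_i|. ∎

## 4. Contracting branches

Give M the metric d₀(x,y)=max_j d(ξ₀^j(x),ξ₀^j(y)). Say that γ is *good at x* if

$$\sigma(\gamma,x)>1\quad\text{and}\quad \|\wedge^2\rho_0^j(\gamma)\|<\tfrac1{16}\|\rho_0^j(\gamma)v^j(x)\|^2\ \text{ for all }j.$$

This is an open condition on x. By (2.3), γ is 1/16-Lipschitz on the set where it is good. By (2.1) and (F2), if γ_n⁻¹→b, then γ_n is eventually good on any given compact subset of M∖{b}.

**Lemma 4.1.** *There are a countable set A₀ and, for each a∈A₀, an element γ_a∈Γ, a compact set K_a⊂M, and a function w_a: M→[0,1] supported in K_a, such that:*

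1. *∑_a w_a(γ_a⁻¹y)=1 for all y outside a finite set of parabolic points;*
2. *the w_a are uniformly Lipschitz;*
3. *γ_a is good on K_a, and there ‖ρ₀^j(γ_a)v^j(x)‖≥η‖ρ₀^j(γ_a)‖, for a uniform η>0;*
4. *A₀ is a finite union of singletons and of sets that a↦γ_a maps injectively into a peripheral subgroup.*

*Proof.* For conical y, the remark before the lemma gives γ_y that is good at γ_y⁻¹y. Let O_y be the open set of y′ such that γ_y is good at γ_y⁻¹y′.

Let y be parabolic with stabilizer Q. Choose a Lipschitz function β₀≥0 with compact support K⊂M∖{y} such that ∑_{p∈Q}β₀∘p>0 on M∖{y}. By properness the sum is locally finite there. So β=β₀/∑_p β₀∘p is Lipschitz, is supported in K, and satisfies ∑_p β∘p⁻¹=1 on M∖{y}. All p∈Q outside a finite set F are good on K. Put O_y=M∖⋃_{p∈F}pK, an open neighborhood of y.

Choose a finite subcover of (O_y) and a Lipschitz partition of unity (ψ_y) subordinate to it. The branches are as follows.

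- A conical y contributes γ_a=γ_y, w_a=ψ_y∘γ_y and K_a=supp w_a.
- A parabolic y contributes, for each p∈Q∖F, the branch γ_a=p, w_a=β·(ψ_y∘p) and K_a=K.

The branches coming from y contribute ψ_y to the sum in (1), except at y itself in the parabolic case. This proves (1). Part (2) follows from (2.4), since p is 1/16-Lipschitz on K. Part (3) follows from (2.1), and (4) holds by construction. ∎

Let S be a finite symmetric generating set of Γ and put A=A₀⊔S. For a∈S set γ_a=a and K_a=M. Decrease η so that the norm inequality in (3) holds for all a∈A.

## 5. Holomorphic limit maps and cocycles

We omit j where possible. Let a∈A, x∈K_a, v=v(x) and g_z=ρ_z(γ_a). Lemmas 3.1 and 4.1 give, with a uniform constant C and for ‖v′‖≤2,

$$\|g_zv'-g_0v\|\le C(|z|+\|v'-v\|)\|g_0v\|,\qquad \|\wedge^2g_z-\wedge^2g_0\|\le C|z|\,\|g_0v\|^2. \tag{5.1}$$

Let B(x)⊂ℙ(ℂ^d) be the closed ball of radius r≤1/4 about ξ₀(x). Each line in B(x) contains a unique vector v′ with v′·v(x)=1, where the dot product is complex bilinear. This vector satisfies ‖v′−v(x)‖≤2r.

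Choose r small, and then 𝔹 small. By (5.1) and (2.3) we can arrange that C(|z|+2r)≤1/2 and that, for a∈A₀ and z∈𝔹,

$$g_z\text{ is }\tfrac14\text{-Lipschitz on }\bigcup_{x\in K_a}B(x),\qquad g_zB(x)\subset B(\gamma_ax)\quad(x\in K_a). \tag{5.2}$$

The inclusion holds because d(g_zξ₀(x),ξ₀(γ_ax))≤r/2 once 𝔹 is small.

**Lemma 5.1.** *After shrinking 𝔹, the limit maps ξ_u extend to ρ_z-equivariant maps ξ_z: M→ℙ(ℂ^d). They are holomorphic in z, jointly continuous on 𝔹×M, and satisfy ξ_z(x)∈B(x).*

*Proof.* Let y=y₀ be conical. By Lemma 4.1(1) we can choose a_n∈A₀ inductively so that y_n:=γ_{a_n}⁻¹y_{n−1}∈K_{a_n}. Put h_n=γ_{a₁}⋯γ_{a_n}. By (5.2), the compact sets ρ_z(h_n)B(y_n)⊂B(y) are nested and have diameter at most 2r·4^{−n}. Their intersection is the point

$$\zeta_z=\lim_n\rho_z(h_n)\xi_0(y_n). \tag{5.3}$$

It is holomorphic in z, and ζ₀=ξ₀(y).

Since the diameters tend to zero, h_n leaves every finite set. Pass to a subsequence with h_n→x⁺, h_n⁻¹→x⁻ and y_n→y_∞. For real u, choose a real line l in the interior of B(y_∞) that is not contained in H_u(x⁻). Then ρ_u(h_n)l tends to ζ_u, and by (F1) it also tends to ξ_u(x⁺). Taking u=0 shows that x⁺=y. Hence ζ_u=ξ_u(y) for all real u, and we set ξ_z(y)=ζ_z.

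Now let x∈M be arbitrary and take conical points x_n→x. For large n the maps z↦ξ_z(x_n) are uniformly bounded in one affine chart. They converge at every real u, to ξ_u(x). By Montel's theorem and the identity theorem they converge locally uniformly in the interior of 𝔹. The limit defines ξ_z(x). The same argument, applied to an arbitrary sequence x_n→x, gives joint continuity. Equivariance follows from the identity theorem. ∎

Define

$$D(x,y)=\max_j\sup_{z\in\mathbb B}d(\xi_z^j(x),\xi_z^j(y)).$$

This metric is continuous and D≥d₀, so it induces the topology of M. **From now on, Lipschitz refers to D.** Every element of Γ is Lipschitz, and the w_a are uniformly Lipschitz. By (5.2), γ_a is 1/4-Lipschitz on K_a for a∈A₀.

For a cocycle τ write τ_a=τ(γ_a,·). Let 𝒞 be the space of cocycles with

$$\|\tau\|=\sup_{a\in A}\frac{\|\tau_a\|_{\mathrm{Lip}(K_a)}}{1+|\gamma_a|}<\infty .$$

It is a Banach space, because A contains the generators.

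Let v_z(x)∈ξ_z(x) be the vector with v_z(x)·v(x)=1. Define b_z by ρ_z(γ)v_z(x)=b_z(γ,x)v_z(γx). Then

$$\frac{b_z(\gamma,x)}{b_0(\gamma,x)}=\frac{\rho_z(\gamma)v_z(x)\cdot\rho_0(\gamma)v(x)}{\|\rho_0(\gamma)v(x)\|^2}. \tag{5.4}$$

This ratio is nonzero, holomorphic in z, and independent of the choice of signs of the vectors v(x). Set

$$\sigma_z^j=\log|b^j_0|+\log(b^j_z/b^j_0),$$

using the branch of the second logarithm that vanishes at z=0. This is a cocycle. For real u it is real, and it differs by a continuous coboundary from the Iwasawa cocycle of (ρ_u,χ_j).

For φ=∑c_jχ_j put σ_{z,φ}=∑c_jσ_z^j. Note that σ_{0,φ₀}=σ.

**Lemma 5.2.** *Uniformly in a∈A and z∈𝔹,*

$$\big\|\sigma^j_z(\gamma_a,\cdot)-\log\|\rho_0^j(\gamma_a)\|\big\|_{\mathrm{Lip}(K_a)}\le C.$$

*The map z↦σ_z^j∈𝒞 is holomorphic.*

*Proof.* On K_a, (5.1) places the ratio (5.4) within 1/2 of 1. So its logarithm is the principal one. Divide g_z and g₀ by ‖g₀‖. They are then uniformly bounded, and ‖g₀v(x)‖≥η. Hence the function in the lemma is bounded, and is a uniformly Lipschitz function of the pair (v(x),v_z(x)).

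Given x and x′, choose signs with ‖v(x)−v(x′)‖≤2D(x,x′). We have v_z(x)=Πv(x)/‖Πv(x)‖², where Π is the orthogonal projection onto ξ_z(x), and the denominator is at least 1−r². Therefore ‖v_z(x)−v_z(x′)‖≤CD(x,x′). This proves the estimate.

By (F2), z↦σ_z^j is bounded in 𝒞. It is holomorphic at each (γ,x), so Cauchy's formula gives norm-convergent Taylor series. ∎

**Lemma 5.3.** *δ(ρ_u,φ)→1 as (u,φ)→(0,φ₀).*

*Proof.* Lemma 3.1 gives Re(σ_z^j−σ₀^j)(γ,x)≤C(1+|γ|). By the Borel–Carathéodory inequality,

$$|\sigma_u^j(\gamma,x)-\sigma_0^j(\gamma,x)|\le C|u|(1+|\gamma|)$$

for small u. Take maxima over x and apply (2.2) to ρ_u and ρ₀. Then use both bounds in (F2). We obtain

$$|\varphi(\kappa(\rho_u(\gamma)))-N(\gamma)|\le C\big(|u|+\|\varphi-\varphi_0\|\big)N(\gamma)+C_{u,\varphi},$$

with C independent of (u,φ). The additive constant does not affect critical exponents. ∎

## 6. The transfer operator

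By the entropy gap (F3), each peripheral series ∑_{p∈Q}e^{−sN(p)} converges for some s<1. Together with the lower bound in (F2) and Lemma 4.1(4), this gives ε₀>0 such that

$$\sum_{a\in A}e^{-N(\gamma_a)+\varepsilon_0|\gamma_a|}<\infty. \tag{6.1}$$

For a small ε>0, fixed below, put ŵ_a=(1−ε)w_a for a∈A₀ and ŵ_a=ε/|S| for a∈S. Then ∑_{a∈A}ŵ_a(γ_a⁻¹y)=1 outside a finite set. Define

$$L_\tau f=\sum_{a\in A}\hat w_a\,e^{-\tau_a}\,f\circ\gamma_a .$$

By (2.4) and Lemma 5.2, the operator f↦ŵ_a e^{−σ_a}τ_a^k f∘γ_a on Lip(M) has norm at most

$$Ce^{-N(\gamma_a)}\|\tau\|^k(1+|\gamma_a|)^k.$$

Expanding the exponential and using (6.1), we see that τ↦L_{σ+τ} is holomorphic for ‖τ‖<ε₀.

If a real cocycle τ near σ has an atomless conformal measure μ_τ, then

$$\int L_\tau f\,d\mu_\tau=\int\sum_a\hat w_a(\gamma_a^{-1}y)f(y)\,d\mu_\tau(y)=\int f\,d\mu_\tau. \tag{6.2}$$

Let μ be an atomless σ-conformal measure, given by (F3).

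**Proposition 6.1.** *For small ε>0, the number 1 is an isolated, algebraically simple eigenvalue of L_σ on Lip(M), with an eigenfunction h>0.*

*Proof.* Let T be the operator L_σ with ε=0. Then Tⁿf=∑_𝐚 W_𝐚·f∘γ_𝐚, summed over words 𝐚∈A₀ⁿ. Here W_𝐚≥0 and ∑_𝐚‖W_𝐚‖_{Lip}<∞, and γ_𝐚 is 4^{−n}-Lipschitz on {W_𝐚>0}. Hence

$$\begin{aligned}|T^nf(x)-T^nf(y)|&\le\sum_{\mathbf a}\min(W_{\mathbf a}(x),W_{\mathbf a}(y))\,|f(\gamma_{\mathbf a}x)-f(\gamma_{\mathbf a}y)|+\|f\|_\infty\sum_{\mathbf a}|W_{\mathbf a}(x)-W_{\mathbf a}(y)|\\&\le\big(4^{-n}\|T^n1\|_\infty\,\mathrm{Lip}(f)+C_n\|f\|_\infty\big)D(x,y).\end{aligned}$$

The unit ball of Lip(M) is precompact in the supremum norm. In this situation Hennion's theorem [H] says that inequalities ‖Tⁿf‖≤r_n‖f‖+C_n‖f‖_∞ bound the essential spectral radius by liminf r_n^{1/n}. So the essential spectral radius of T is at most R/4, where R is its spectral radius.

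By (6.2), R≥1. Thus T has an eigenvalue of modulus R. But (6.2) and positivity give ∫|Tf|dμ≤∫|f|dμ, and μ has full support. So R=1.

The essential spectral radius is upper semicontinuous. Hence that of L_σ is less than 1 for small ε. By (6.2), 1 is then an isolated eigenvalue of L_σ of finite multiplicity.

Let f be real with L_σf=f. Then |f|≤L_σ|f|, and the two sides have the same integral. So |f|, f⁺ and f⁻ are all fixed. If a nonnegative fixed function vanishes at x, then it vanishes on Sx, because ε>0. It therefore vanishes on the dense set Γx, and so everywhere. Consequently every nonzero real fixed function has a strict constant sign. The eigenspace is therefore spanned by some h>0.

Finally, (L_σ−1)f=h is impossible, since the left side has integral zero. ∎

Normalize ∫h dμ=1. By analytic perturbation theory, for τ near σ the spectrum of L_τ in a fixed small disc about 1 is a single simple eigenvalue λ(τ), holomorphic in τ. By (6.2),

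$$\lambda(\tau)=1\quad\text{if }\tau\text{ is real, close to }\sigma,\text{ and has an atomless conformal measure.} \tag{6.3}$$

The derivative of λ at σ is −m, where

$$m(\tau)=\sum_a\int\hat w_a e^{-\sigma_a}\tau_a\,h\circ\gamma_a\,d\mu=\int h(y)\sum_a(\hat w_a\tau_a)(\gamma_a^{-1}y)\,d\mu(y).$$

Since σ_a>1 on K_a for a∈A₀, we have m(σ)≥1−ε−ε·max_{a∈S}‖σ_a‖_∞. We fix ε so small that Proposition 6.1 holds and m(σ)>0.

**Proof of Theorem A.** Openness follows from Lemma 5.3. The function F(s,u,φ)=λ(sσ_{u,φ}) is real valued and analytic near (1,0,φ₀). At that point ∂_sF=−m(σ)≠0.

By Lemmas 5.2 and 5.3, the cocycle δ(ρ_u,φ)σ_{u,φ} is close to σ. By (F3) and (6.3),

$$F(\delta(\rho_u,\varphi),u,\varphi)=1.$$

Since δ(ρ_u,φ) is close to 1, it is the analytic solution given by the implicit function theorem. ∎

## 7. Kleinian groups

**Proof of Corollary B.** Elementary groups have finite limit sets. Geometric finiteness is characterized by the dynamics on the limit set, so quasiconformal conjugacy preserves it. A finitely generated, geometrically infinite subgroup of PSL(2,ℂ) has a limit set of dimension 2 [BJ].

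For a non-elementary geometrically finite group, the dimension equals the critical exponent [BJ]. So it suffices to check (C1) and (C2) for an analytic family of quasiconformal deformations.

Fix P∈𝒫 and u. Conjugate so that ρ₀(P) and ρ_u(P) both fix ∞. They are then discrete groups of isometries of ℝ^{n−1}.

*(C2).* By Bieberbach's theorem, ρ_u(P) acts cocompactly on an affine subspace. So 1+|ρ_u(p)(0)| is comparable to 1+|p|_P, where |p|_P is word length in P. Therefore

$$d_{\mathbb H^n}(o,\rho_u(p)o)=2\log(1+|p|_P)+O_u(1),$$

which gives (C2).

*(C1)* (compare [EZ]). Fix p∈P and let O_u be the orthogonal part of ρ_u(p). Then

$$\|O_u^k-I\|=\limsup_{x\to\infty}\frac{|\rho_u(p)^kx-x|}{|x|}.$$

The conjugacy is a quasiconformal self-map of ℝ^{n−1}, so it is quasisymmetric with some distortion function ω. Applying this to the triples (x, ρ₀(p)^k x, 0) gives ‖O_u^k−I‖≤ω(‖O₀^k−I‖).

So O₀^k↦O_u^k extends to a continuous homomorphism on the closure of ⟨O₀⟩. Each eigenvalue of O_u is then the value at O₀ of one of the countably many characters of this compact group. Hence the eigenvalues of Ad ρ_u(p) lie in a fixed countable set. By continuity they are constant. ∎

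## 8. The pressure metric

We first compute the second derivative of λ by the usual Markov chain variance calculation.

**Lemma 8.1.** *Let τ∈𝒞 be real with m(τ)=0. Then D²λ_σ(τ,τ)≥0. If equality holds, then τ(γ,x)=0 whenever γx=x.*

*Proof.* Put p_a=ŵ_a e^{−σ_a}(h∘γ_a)/h, so that ∑p_a=1. For a family of functions (F_a), write E[F_a]=∫∑_a p_aF_a h dμ. Then m(τ)=E[τ_a], and E[f∘γ_a]=E[f] for continuous f.

Take real eigenfunctions f_t=1+tf+O(t²), analytic in t, with

$$\sum_ap_ae^{-t\tau_a}f_t\circ\gamma_a=\lambda(\sigma+t\tau)f_t .$$

Differentiating once gives ∑p_a(f∘γ_a−τ_a)=f. Differentiating twice and integrating against h dμ gives

$$D^2\lambda_\sigma(\tau,\tau)=E[\tau_a^2-2\tau_a\,f\circ\gamma_a]=E\big[(f\circ\gamma_a-\tau_a-f)^2\big],$$

where the second equality uses the first-order identity.

For a∈S we have p_a>0 everywhere. So if the right side vanishes, then τ(γ,x)=f(γx)−f(x) for all generators γ, and hence for all γ∈Γ. ∎

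### Proof of Theorem C

**Step 1: analyticity.** The family ρ_u×ρ_v into G×G is relatively Anosov and cusp-preserving. By Theorem A,

$$\Delta(u,v,t)=\delta(\rho_u\times\rho_v,(\varphi,t\varphi))$$

is analytic near t=0. Put i=−∂_t log Δ(u,v,0). We show that I(u,v)=i.

Fix ε′>0 and a small t>0. A class in R_T(u) with ℓ_v≤(i−ε′)ℓ_u has (ℓ_u+tℓ_v)-length at most (1+t(i−ε′))T. By (F4), such classes have exponential growth rate at most

$$\Delta(u,v,t)\big(1+t(i-\varepsilon')\big)=\delta(u)\big(1-t\varepsilon'+O(t^2)\big)<\delta(u).$$

Taking t<0 gives the same conclusion for classes with ℓ_v≥(i+ε′)ℓ_u. By (F4), both kinds are a vanishing proportion of R_T(u). The ratios ℓ_v/ℓ_u are bounded, by (F2). So I(u,v)=i, and J is analytic.

**Step 2: the Hessian.** Work at u=0 with φ=φ₀ and δ(0)=1. Write σ_v=σ_{v,φ} and τ_v=δ(v)σ_v. By (F3) for the product representation and (6.3),

$$\lambda\big(\Delta(0,v,t)(\sigma+t\sigma_v)\big)=1.$$

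Differentiating at t=0 gives I(0,v)=m(σ_v)/m(σ). Hence J(0,v)=m(τ_v)/m(σ).

Restrict to the path v=tX, and let dots denote derivatives at t=0. Differentiating λ(τ_{tX})=1 twice gives

$$m(\dot\tau)=0,\qquad m(\ddot\tau)=D^2\lambda_\sigma(\dot\tau,\dot\tau).$$

So J(0,·) is critical at 0, and

$$\mathbf P_0(X)=D^2\lambda_\sigma(\dot\tau,\dot\tau)/m(\sigma)\ge0.$$

Suppose 𝐏₀(X)=0. For loxodromic γ with attracting and repelling fixed points γ^±, we have σ_v(γ,γ⁺)=ℓ_v(γ). Lemma 8.1 then gives

$$\dot\ell(\gamma)=K\ell_0(\gamma)\ \text{ for all loxodromic }\gamma,\qquad\text{where } K=-\dot\delta. \tag{8.1}$$

**Step 3: a trace identity.** We pass to traces as in [BCLS]. Write ρ_t for ρ_{tX}, and fix a loxodromic γ. By (F1), ρ₀^j(γ) is proximal. For small complex t, let π_j(t) be the rank one spectral projection for the top eigenvalue of ρ_t^j(γ). Put

$$f_j(t,g)=\operatorname{tr}\big(\pi_j(t)\rho_t^j(g)\big),\qquad f_j(g)=f_j(0,g).$$

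Then f_j(g)≠0 exactly when gγ⁺≠γ⁻.

For such g, the element γ^k g is loxodromic for large k. Divide ρ_t^j(γ^k g) by the k-th power of the top eigenvalue of ρ_t^j(γ). The quotient converges to π_j(t)ρ_t^j(g), uniformly in small complex t. Hence ℓ_t(γ^k g)−kℓ_t(γ) converges to ∑c_j log|f_j(t,g)|, together with its t-derivative. By (8.1),

$$\sum_jc_j\frac{\dot f_j(g)}{f_j(g)}=K\sum_jc_j\log|f_j(g)|\qquad(g\gamma^+\ne\gamma^-). \tag{8.2}$$

**Lemma 8.2.** *K=0.*

*Proof.* Choose a loxodromic g with no fixed point in common with γ. By (F1), |f_j(gⁿ)| is comparable to ‖ρ₀^j(gⁿ)‖ for large |n|. By (F2),

$$\sum_jc_j\log|f_j(g^n)|\to+\infty\quad\text{as }n\to+\infty\text{ and as }n\to-\infty. \tag{8.3}$$

Replace g by a power so that the eigenvalues of the ρ₀^j(g) generate a free abelian group 𝒱⊂ℂ^×. Choose a homomorphism Log: 𝒱→ℂ with exp∘Log=id, and put ν^z=e^{z Log ν}.

The sequences f_j(gⁿ) and ḟ_j(gⁿ), n∈ℤ, are finite sums ∑_{ν∈𝒱}q_ν(n)νⁿ with polynomial coefficients. Replacing n by z extends them to entire functions α_j and β_j of exponential type. By proximality,

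$$\alpha_j(z)=C_j\nu_j^z\,(1+\epsilon_j(z)),$$

where C_j and ν_j are real and nonzero, and ε_j involves only terms with |ν|<1.

Put Ψ=∑c_jβ_j/α_j. For large real z, consider

$$\Psi(z)-K\sum_jc_j\big(\log|C_j|+z\log|\nu_j|+\log(1+\epsilon_j(z))\big). \tag{8.4}$$

Expand (1+ε_j)⁻¹ and log(1+ε_j) in powers of ε_j. This writes (8.4) as an absolutely convergent series ∑_{ν∈𝒱}q_ν(z)ν^z with polynomial coefficients. For each R>0, only finitely many terms have |ν|≥R, and the remaining terms sum to O(R₁^z) for some R₁<R.

By (8.2), the series vanishes at all large integers. A nontrivial finite sum ∑q_ν(n)νⁿ with distinct ν of modulus one cannot tend to zero. Applying this to the terms of largest modulus shows that every q_ν is zero. So (8.4) vanishes for all large real z.

Differentiating and continuing meromorphically, we get

$$\Psi'=K\sum_jc_j\,\alpha_j'/\alpha_j+\text{const}\quad\text{on }\mathbb C.$$

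The right side has at most simple poles, so Ψ is entire. Moreover, Re Ψ−K∑c_j log|α_j| has constant gradient, so it is real affine.

By Jensen's formula and exponential type, the mean of |log|α_j|| on the circle |z|=R is O(R). The same then holds for |Re Ψ|, so Ψ is affine. By (8.2) and (8.3), this forces K=0. ∎

**Step 4: Zariski density.** Let G be simple and ρ₀ Zariski dense. Replacing G by its image under ⊕Φ_j, we may treat it as linear. The right-translated derivative Y(g)∈𝔤 of ρ_t(g) is the cocycle representing X. The map g↦(Y(g),ρ₀(g)) is a homomorphism into 𝔤⋊G.

Let 𝔥 be the Lie algebra of the Zariski closure of its image. It projects onto the Lie algebra of G. Its intersection with the abelian factor 𝔤 is therefore Ad-invariant, so it is 0 or 𝔤.

Suppose it is 𝔤. By (8.2) and Lemma 8.2, the polynomial function (∏f_j)²∑c_jḟ_j/f_j on 𝔤⋊G vanishes on the image of Γ. It therefore vanishes at (Y,1) for every Y∈𝔤. Since tr π_j(t)=1 for all t, this says

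$$\sum_jc_j\operatorname{tr}\big(\pi_j(0)\,d\Phi_j(Y)\big)=0\qquad(Y\in\mathfrak g).$$

Conjugate so that the images of the π_j(0) are the highest weight lines. For Y∈𝔞, the left side is then φ(Y). So φ=0, which contradicts δ<∞.

Thus 𝔥 is the graph of a derivation of 𝔤, and this derivation is inner. After conjugating by an element of the abelian factor, 𝔥 is the Lie algebra of 0⋊G, whose normalizer is 0⋊G. So the cocycle Y is a coboundary.

Conversely, suppose Y is a coboundary. Conjugating the path by a one-parameter subgroup leaves J unchanged and makes its derivative at 0 vanish. By (5.3) and (5.4), the derivative of σ_{tX} then vanishes. So τ̇=δ̇σ. Since m(τ̇)=0, we get τ̇=0 and 𝐏₀(X)=0. ∎

**Corollary 8.3.** *The θ-growth indicator ψ of a Zariski dense relatively θ-Anosov group is real analytic on the interior of the θ-limit cone.*

*Proof.* We use Quint's duality, in the form recalled in [RW, §1.2]. For v in the interior of the cone, ψ(v)=min_{φ∈𝒟}φ(v), where 𝒟 is a closed convex set with boundary {δ=1}.

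Near φ₀ this boundary is the analytic hypersurface λ(σ_{0,φ})=1. By Benoist's theorem [B], the Jordan projections of loxodromic elements span 𝔞. So for φ≠0 the cocycle σ_{0,φ} has a nonzero period. By Lemma 8.1, the second fundamental form of the hypersurface is definite. Its Gauss map is thus a local analytic diffeomorphism, and the minimizing φ depends analytically on v. ∎

## 9. Proof of Theorem D

**The groups.** Let R_ω be the rotation of ℝ³ by the angle ω about the e₃-axis. For a small fixed r>0, put

$$p_\vartheta(x)=R_\vartheta(x+e_1)-e_1+e_3,\qquad \iota(x)=r^2x/|x|^2,\qquad B=\{|x|\le r\}.$$

Apply Poincaré's polyhedron theorem to the polyhedron in ℍ⁴ with walls over the planes x₃=±1/2 and the sphere ∂B. It shows that ⟨p_ϑ,ι⟩≅ℤ∗ℤ/2 is discrete and geometrically finite, and that its maximal parabolic subgroups are the conjugates of ⟨p_ϑ⟩.

Its orientation-preserving subgroup is free on p_ϑ and ιp_ϑι, and has the same limit set Λ_ϑ. This defines ρ_ϑ. Condition (C2) holds as in §7. Let δ(ϑ) be the Hausdorff dimension of Λ_ϑ, which equals the critical exponent.

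For n≠0, the map g_n=ιp_ϑⁿ contracts B into itself, with conformal derivative |g_n′(x)|=r²/|p_ϑⁿx|²≍r²/n². The set (Λ_ϑ∩B)∖{0} is the disjoint union of the sets g_n(Λ_ϑ∩B). Put

$$\mathcal L_{s,\vartheta}f=\sum_{n\ne0}|g_n'|^s\,f\circ g_n .$$

Take the atomless Patterson–Sullivan measure for the Euclidean metric, restrict it to B and normalize it. The resulting probability measure μ_ϑ satisfies

$$\int\mathcal L_{\delta(\vartheta),\vartheta}f\,d\mu_\vartheta=\int f\,d\mu_\vartheta. \tag{9.1}$$

Taking f=1 shows that 1/2<δ(ϑ)<1 when r is small.

**Isolating the singular term.** For x∈ℂ³ write q(x)=x·x, and put

$$Y=e_3+t\big(R_\omega(x+e_1)-e_1\big).$$

Then p_ϑⁿx=nY when t=1/n and ω=nϑ. At x=0 we have q(Y)≥1 for real t and ω. So there is a complex ball Ω about 0, independent of r, on which Re q(Y)≥1/2 for all t∈[−1,1] and ω∈ℝ.

Let E be the Banach space of bounded holomorphic functions on Ω. For small r, both B and the values of r²tY/q(Y) lie in ½Ω. Hence

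$$F(s,t,\omega)f=r^{2s}q(Y)^{-s}f\big(r^2tY/q(Y)\big)$$

is a real analytic family of compact operators on E, periodic in ω. We have

$$\mathcal L_{s,\vartheta}=\sum_{n\ne0}|n|^{-2s}F(s,1/n,n\vartheta).$$

Now

$$q(Y)=1+2tx_3+t^2\big(q(x+e_1)+1-2e_1\cdot R_\omega(x+e_1)\big).$$

Taylor expansion in t therefore gives

$$F=F_0(s)+tF_1(s)+t^2\big(F_2(s)+\cos\omega\;T_s+\sin\omega\;T_s'\big)+t^3F_3(s,t,\omega),$$

where all terms are analytic and

$$T_sf(x)=r^{2s}\Big(2s(1+x_1)f(0)+r^2\big((1+x_1)\partial_1f(0)+x_2\,\partial_2f(0)\big)\Big).$$

When we sum over n, the sine terms cancel between n and −n. The series ∑|n|^{−2s}n^{−3}F₃(s,1/n,nϑ) can be differentiated three times in (s,ϑ) for s>1/2. Therefore

$$\mathcal L_{s,\vartheta}=\mathcal N(s,\vartheta)+Z(s,\vartheta)\,T_s,\qquad Z(s,\vartheta)=\sum_{n\ne0}\frac{\cos n\vartheta}{|n|^{2s+2}},$$

where 𝒩 is C³ in operator norm.

**The singular term moves the eigenvalue.** Let s₀=δ(0) and ℒ=ℒ_{s₀,0}. By the Ruelle–Perron–Frobenius theorem for conformal iterated function systems [MU], ℒ^k f→(∫f dμ₀)h uniformly on B for every continuous f, where h>0.

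The operator ℒ is compact on E, and 1 lies in its spectrum by (9.1). Restriction from E to B is injective. So h∈E, and 1 is an algebraically simple eigenvalue of ℒ on E.

For small r, log|g_n′| is 4-Lipschitz on B and g_n is ½-Lipschitz on B. So ℒ preserves the class of positive functions whose logarithm is 8-Lipschitz. Hence |∇h(0)|≤8h(0), and on B

$$T_{s_0}h\ge r^{2s_0}h(0)\big(1-r-8r^2(1+r)\big)>0 .$$

Let λ(s,ϑ,w) be the eigenvalue near 1 of 𝒩(s,ϑ)+wT_s. It is a real C³ function near (s₀,0,Z(s₀,0)). At that point ∂_wλ=∫T_{s₀}h dμ₀>0.

**Conclusion.** Suppose δ is C³ near 0. By (9.1),

$$\lambda\big(\delta(\vartheta),\vartheta,Z(\delta(\vartheta),\vartheta)\big)=1.$$

Solving for w by the implicit function theorem shows that ϑ↦Z(δ(ϑ),ϑ) is C³. The Riemann zeta function is analytic on (1,∞), so

$$\mathcal E(\vartheta)=\sum_{n\ne0}\frac{\cos n\vartheta-1+n^2\vartheta^2/2}{|n|^{2\delta(\vartheta)+2}}$$

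is also C³.

However, cos y−1+y²/2≍min(y⁴,y²). Splitting the sum at |n|=1/|ϑ| gives

$$\mathcal E(\vartheta)\asymp|\vartheta|^{2\delta(\vartheta)+1}.$$

The exponent tends to 2s₀+1∈(2,3). So ℰ is o(ϑ²) but not O(|ϑ|³), which contradicts Taylor's theorem. ∎

## References

- [AR] J. Anderson, A. Rocha, *Analyticity of Hausdorff dimension of limit sets of Kleinian groups*, Ann. Acad. Sci. Fenn. Math. 22 (1997).
- [B] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).
- [BCK] H. Bray, R. Canary, L.-Y. Kao, *Pressure metrics for deformation spaces of quasifuchsian groups with parabolics*, arXiv:2006.06184.
- [BCKM] H. Bray, R. Canary, L.-Y. Kao, G. Martone, *Pressure metrics for cusped Hitchin components*, Adv. Math. 435 (2023).
- [BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).
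- [BCZZ] P.-L. Blayac, R. Canary, F. Zhu, A. Zimmer, *Counting, mixing and equidistribution for GPS systems with applications to relatively Anosov groups*, arXiv:2404.09718.
- [BJ] C. Bishop, P. Jones, *Hausdorff dimension and Kleinian groups*, Acta Math. 179 (1997).
- [CZZ] R. Canary, T. Zhang, A. Zimmer, *Patterson–Sullivan measures for relatively Anosov groups*, Math. Ann. 392 (2025).
- [EZ] V. Erlandsson, S. Zakeri, *On Margulis cusps of hyperbolic 4-manifolds*, arXiv:1304.5316.
- [H] H. Hennion, *Sur un théorème spectral et son application aux noyaux lipchitziens*, Proc. Amer. Math. Soc. 118 (1993).
- [HS] S. Huo, W. Shao, *Markov maps and quasi-conformal deformations associated to geometrically finite Kleinian groups*, arXiv:2610.19533.
- [KOZ] D. Kim, H. Oh, A. Zimmer, *Strict concavity of the growth indicator function for relatively Anosov groups*, arXiv:2607.13760.
- [MU] R. D. Mauldin, M. Urbański, *Graph Directed Markov Systems*, Cambridge Univ. Press, 2003.
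- [Q] J.-F. Quint, *Mesures de Patterson–Sullivan en rang supérieur*, Geom. Funct. Anal. 12 (2002).
- [R] D. Ruelle, *Repellers for real analytic maps*, Ergodic Theory Dynam. Systems 2 (1982).
- [RW] E. Reyes, T. Wang, *Regularity of Manhattan manifolds and exact dimensionality for relatively Anosov groups*, arXiv:2607.13730.
- [Sa] A. Sambarino, *Asymptotic properties of infinitesimal characters and applications*, arXiv:2406.06250.
- [ST] B. Schapira, S. Tapie, *Regularity of entropy, geodesic currents and entropy at infinity*, arXiv:1802.04991.
- [Su] D. Sullivan, *Quasiconformal homeomorphisms and dynamics II*, Acta Math. 155 (1985).
- [W] T. Weisman, *An extended definition of Anosov representation for relatively hyperbolic groups*, arXiv:2205.07183.
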